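\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\tp}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}\,}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\KK}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\triangleright}
\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{parag}{}[section]
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}
\title{On the Jacobson radical of Hopf module algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Jacobson radical of an arbitrary algebra $A$ is stable under every action of a
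finite dimensional cosemisimple Hopf algebra $H$. In characteristic zero this answers a question
going back to Fisher. For semisimple $H$ we compute the radicals of $A\#H$ and $A^H$, and we extend
Clifford's theorem to smash products. The main tool is a result on fusion categories acting on
abelian categories: the action takes simple objects to semisimple objects of finite length,
with no finiteness assumption on the abelian category.\\[12pt]
{\small \underline{Key words}: Jacobson radical, smash product, Clifford theory, fusion category.\\
\underline{AMS classification codes}: 16T05, 16N20, 16S40, 18M20.}
\end{abstract}

\section{Introduction}
A finite group $G$ can be a symmetry of an algebra $A$ in two ways, through automorphisms or through a
grading. The Jacobson radical $J(A)$ respects both. This is obvious for automorphisms, and for gradings
it is a theorem of Cohen and Montgomery, \cite{CM}. In either case $A$ is a module algebra over a finite
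dimensional Hopf algebra $H$, namely the group algebra of $G$ or its dual. A question that goes back to
J.~R.~Fisher, \cite{F1}, see also \cite{LMS}, asks whether
$$H\tr J(A)\subset J(A)$$
for every semisimple Hopf algebra $H$ over a field of characteristic zero and every $H$-module algebra $A$.
We show that the answer is positive. Over an arbitrary field, this inclusion holds for all $A$
if and only if $H$ is cosemisimple.

We also settle the companion question on semiprimitivity of smash products. For semisimple $H$ over any
field we obtain
$$J(A\#H)=\bigl(J(A):H\bigr)\#H,\qquad J(A^H)=J(A)\cap A^H,$$
where $(J(A):H)$ is the largest $H$-stable ideal contained in $J(A)$. These formulas come from a statement
about simple modules. Suppose a fusion category $\Cc$ acts on an abelian category, and let $M$ be a simple
object of the latter. We prove that $M\tp W$ is semisimple for every $W\in\Cc$ and that
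$$\mathrm{length}(M\tp W)\leq \mathrm{FPdim}(W)^2.$$
It follows, for instance, that a simple $A\#H$-module with $H$ cosemisimple is a direct sum of at most
$\dim H$ simple $A$-modules.

Earlier results for general semisimple $H$ impose finiteness conditions on $A$. Linchenko treated finite
dimensional algebras in characteristic zero by means of traces, \cite{L}. Linchenko, Montgomery, and Small
extended this to PI-algebras that are affine or algebraic, \cite{LMS}. They also showed that
the problem for the Jacobson radical is at least as strong as its analog for the prime radical.
Artinian and Noetherian algebras were studied by Skryabin, \cite{S1,S2}. On the categorical side,
the case of finite module categories is covered by the proof of the Etingof--Ostrik conjecture due to
Coulembier, Stroi\'nski, and Tubbenhauer, \cite{CST}. For an arbitrary simple module neither traces nor
lengths are available at the outset. We replace them by an identity in $\Cc$ itself, which forces a splitting
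in every sufficiently long chain of epimorphisms onto simple objects.

Section \ref{sPre} fixes the notation. In Section \ref{sIns} we state the identity and apply it to chains of
epimorphisms. The semisimplicity theorem is proved in Section \ref{sSS}, and Section \ref{sChain}
derives from it that the action preserves chain conditions. Section \ref{sCl} contains Clifford theory
for smash products. Our main theorem, on the Jacobson radical, is in Section \ref{sRad}.
The proof of the identity, Theorem \ref{insertion}, is postponed to the Appendix.

\section{Preliminaries}
\label{sPre}
\begin{parag}
Let $\KK$ be a field. Algebras are associative and unital unless stated otherwise, and modules are left
modules. By $H$ we denote a finite dimensional Hopf algebra\footnote{The standard facts on Hopf algebras
and tensor categories used below can be found in \cite{M} and \cite{EGNO}.} over $\KK$, with counit $\ve$,
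antipode $\gamma$, and coproduct $\Delta(h)=h_{(1)}\tp h_{(2)}$. The category of finite dimensional
$H$-modules is denoted by $\Rep H$.

The algebra $H$ is semisimple if and only if it has a two-sided integral $e$ with $\ve(e)=1$.
So semisimplicity survives extension of scalars. One calls $H$ cosemisimple if $H^*$ is semisimple.
In characteristic zero the two properties are equivalent, \cite{LR}.
\end{parag}

\begin{parag}
\label{cat}
Throughout the paper, $\Cc$ is a monoidal category of one of the following kinds:
\begin{itemize}
\item[(a)] a fusion category over an algebraically closed field $\KK$ of any characteristic;
\item[(b)] $\Rep H$ for a semisimple Hopf algebra $H$ over an arbitrary field $\KK$.
\end{itemize}
Associativity constraints are suppressed. We write $d(W)$ for the Frobenius--Perron dimension of $W$ in case
(a) and for $\dim_\KK W$ in case (b). This function is additive, multiplicative, and invariant under
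duality. Let $W_a$ run over the simple objects of $\Cc$. The real Grothendieck algebra contains an element
$\mathrm{reg}=\sum_a r_a[W_a]$, with all $r_a>0$, such that
\begin{equation}
\label{reg}
[W]\cdot\mathrm{reg}=\mathrm{reg}\cdot[W]=d(W)\,\mathrm{reg},\qquad W\in\Cc.
\end{equation}
One takes $r_a=d(W_a)$ in case (a) and $\mathrm{reg}=[H]$ in case (b). An object of $\Cc$ is a
{\em generator} if it contains every $W_a$ as a direct summand.
\end{parag}

\begin{parag}[Module categories]
By a {\em $\Cc$-category} we mean a $\KK$-linear abelian category $\Ac$, either Grothendieck or essentially
small, which is a right module category over $\Cc$ with a bilinear action $(M,W)\mapsto M\tp W$.
Objects of $\Ac$ may have infinite length, and its $\Hom$-spaces may have infinite dimension.
Rigidity of $\Cc$ gives natural isomorphisms
\begin{equation}
\label{adj}
\begin{array}{rcl}
\Hom(M\tp W,L)&\simeq&\Hom(M,L\tp W^*),\\[3pt]
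\Hom(M,L\tp W)&\simeq&\Hom(M\tp {}^*W,L).
\end{array}
\end{equation}
Hence the functor $-\tp W$ is exact and preserves all colimits that exist in $\Ac$.
The length of an object $M$ is denoted by $\ell(M)$.
\end{parag}

\begin{parag}[Comodule algebras]
\label{comod}
Let $B$ be a right $H$-comodule algebra with coaction $b\mapsto b_{(0)}\tp b_{(1)}$. For a $B$-module $M$
and $W\in\Rep H$, the space $M\tp W$ is a $B$-module via
\begin{equation}
\label{act}
b(m\tp w)=b_{(0)}m\tp b_{(1)}w.
\end{equation}
For semisimple $H$ this makes the category of all $B$-modules a $\Rep H$-category.

An $H$-module algebra $A$, with the action denoted by $\tr$, supplies two comodule algebras.
First, $A$ itself is a right $H^*$-comodule algebra, the coaction being defined by
$h\tr a=a_{(0)}\langle a_{(1)},h\rangle$. Second, the smash product $A\#H$, in which
$ha=(h_{(1)}\tr a)h_{(2)}$, is a right $H$-comodule algebra via $\id\tp\Delta$, and its subalgebra of
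coinvariants is $A$. Any basis of $H$ is a basis of $A\#H$ both as a left and as a right $A$-module.

Suppose $H$ is semisimple and put $B=A\#H$. Since $eae=(e\tr a)e$ for $a\in A$, the map $a\mapsto ae$
is an isomorphism from the algebra of invariants $A^H$ onto $eBe$.
\end{parag}

\section{Insertions of invariants}
\label{sIns}
\begin{parag}
Fix an object $V\in\Cc$ and an integer $N\geq1$.
\begin{definition}
An {\em insertion} is a morphism of the form
$$t_{ij}=\id_V^{\tp i}\tp t\tp\id_V^{\tp(N-j)}\colon\ V^{\tp(N-j+i)}\to V^{\tp N},$$
where $0\leq i<j\leq N$ and $t\in\Hom\bigl(\one,V^{\tp(j-i)}\bigr)$.
\end{definition}
\begin{thm}
\label{insertion}
For every $V\in\Cc$ there exists $N\geq 1$ such that $V^{\tp N}$ is the sum of the images of insertions.
\end{thm}
\begin{proof}
It is given in the Appendix, which relies only on Section \ref{sPre}.
\end{proof}
\begin{example}
Let $\Cc$ be the category of vector spaces graded by a finite group $G$. Then one can take $N=|G|$, because
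a word of length $|G|$ in the elements of $G$ contains a nonempty segment with product $1$.
\end{example}
\begin{example}
For $\Cc=\Rep H$, the theorem says that a non-unital $H$-module algebra with no nonzero invariants is
nilpotent. For group algebras this is a result of Bergman and Isaacs, \cite{BI}. As a property of a
Hopf algebra, it was singled out by Bahturin and Linchenko, \cite{BL}.
\end{example}
\end{parag}

\begin{parag}
We shall use Theorem \ref{insertion} only through the following consequence.
\begin{propn}
\label{chain}
Let $V$ and $N$ be as in Theorem \ref{insertion}. Let $M_0,\ldots,M_N$ be simple objects of a $\Cc$-category,
and let $p_j\colon M_{j-1}\tp V\to M_j$, $j=1,\ldots,N$, be epimorphisms. Then at least one of the
$p_j$ splits.
\end{propn}
\begin{proof}
Define epimorphisms $P_{ij}\colon M_i\tp V^{\tp(j-i)}\to M_j$ for $i\leq j$ by
$$P_{ii}=\id,\qquad P_{ij}=p_j\circ(P_{i,j-1}\tp\id_V).$$
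The category $\Cc$ is semisimple, so the identity of $V^{\tp N}$ is a finite sum of morphisms each of which
factors through an insertion. Since $P_{0N}\neq0$, there is an insertion $t_{ij}$ with
$P_{0N}\circ(\id_{M_0}\tp t_{ij})\neq0$. Put $f=P_{ij}\circ(\id_{M_i}\tp t)\colon M_i\to M_j$. Then
$$P_{0N}\circ(\id_{M_0}\tp t_{ij})=P_{jN}\circ\bigl((f\circ P_{0i})\tp\id_V^{\tp(N-j)}\bigr).$$
Therefore $f\neq0$, and $f$ is an isomorphism by Schur's lemma. As $j>i$, we have $f=p_j\circ g$ for some
$g\colon M_i\to M_{j-1}\tp V$. The morphism $g\circ f^{-1}$ is a section of $p_j$.
\end{proof}
\end{parag}

\section{Semisimplicity of tensor products}
\label{sSS}
\begin{parag}
First we make sure that there are enough simple quotients.
\begin{propn}
\label{fg}
Let $M$ be a simple object of a Grothendieck $\Cc$-category, and let $W\in\Cc$. Then $M\tp W$ is not a
directed union of proper subobjects. In particular, each proper subobject of $M\tp W$ lies in a maximal one.
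\end{propn}
\begin{proof}
Suppose $M\tp W$ is the directed union of subobjects $L_\alpha$. Then $M\tp W\tp W^*$ is the directed union
of the $L_\alpha\tp W^*$. Their preimages under the coevaluation $M\to M\tp W\tp W^*$ have union $M$.
Since $M$ is simple, one of these preimages equals $M$. By (\ref{adj}), the identity of $M\tp W$ factors
through the corresponding $L_\alpha$. The last assertion follows by Zorn's lemma.
\end{proof}
\begin{thm}
\label{ss}
Let $M$ be a simple object of a $\Cc$-category $\Ac$. Then $M\tp W$ is a finite direct sum of simple
objects for every $W\in\Cc$.
\end{thm}
\begin{proof}
Assume first that $\Ac$ is a Grothendieck category, and fix a generator $V$ of $\Cc$. Call a simple object
$L$ {\em good} if every epimorphism from $L\tp V$ onto a simple object splits.

Let $L$ be good. If the socle of $L\tp V$ were proper, it would lie in a maximal subobject, by Proposition
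\ref{fg}. That subobject would have a simple complement, which is not contained in the socle. This is absurd,
so $L\tp V$ is a sum of simple objects. By Proposition \ref{fg} again, finitely many of them suffice.
Every object of $\Cc$ is a summand in a multiple of $V$. Hence the theorem holds for $L$.

Now put $M_0=M$. If $M_0$ is not good, choose a non-split epimorphism $M_0\tp V\to M_1$ with $M_1$ simple,
and continue in the same way from $M_1$. By Proposition \ref{chain}, this process stops at a good object $M_n$.
The composite $M\tp V^{\tp n}\to M_n$ is nonzero, so (\ref{adj}) gives an embedding
$M\hookrightarrow M_n\tp(V^{\tp n})^*$. Thus $M\tp W$ is a subobject of $M_n\tp(V^{\tp n})^*\tp W$,
which is semisimple of finite length.

Next, let $\Ac$ be essentially small. It embeds fully and exactly in the Grothendieck category
$\mathrm{Ind}\,\Ac$ of ind-objects, and the action of $\Cc$ extends to $\mathrm{Ind}\,\Ac$. The object $M$
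remains simple there. Indeed, a nonzero subobject of $M$ receives a nonzero morphism from an object of $\Ac$,
and the resulting morphism to $M$ is an epimorphism. So $M\tp W$ is a finite direct sum of simple
ind-objects. These summands are images of idempotent endomorphisms of $M\tp W$, hence they belong to $\Ac$.
\end{proof}
\end{parag}

\begin{parag}[Bounds on the length]
By Theorem \ref{ss}, the action of $\Cc$ preserves objects of finite length. For such an object $L$ put
$$\mu(L)=\sum_a r_a\,\ell(L\tp W_a).$$
The function $\mu$ is additive on exact sequences and positive on nonzero objects. Equation (\ref{reg}) yields
\begin{equation}
\label{mu}
\mu(L\tp W)=d(W)\mu(L).
\end{equation}
\begin{corollary}
\label{bounds}
Let $\Ac$ be a $\Cc$-category and $W\in\Cc$.
\begin{enumerate}
\item[(i)] If $M\in\Ac$ is simple, then $\ell(M\tp W)\leq d(W)^2$.
\item[(ii)] Suppose $L\in\Ac$ has a simple quotient, and $L$ embeds in $M\tp W$ for each of its simple
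quotients $M$. Then $L$ is semisimple and $\ell(L)\leq d(W)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) If $M'$ is a simple summand of $M\tp W$, then $M$ embeds in $M'\tp W^*$. So $\mu(M')\geq\mu(M)/d(W)$,
while $\mu(M\tp W)=d(W)\mu(M)$.

(ii) By Theorem \ref{ss}, $L$ is semisimple of finite length. Let $M$ be a simple summand of $L$ with the
least value of $\mu$. Then $\ell(L)\mu(M)\leq\mu(L)\leq d(W)\mu(M)$.
\end{proof}
\end{parag}

\section{Chain conditions}
\label{sChain}
\begin{parag}
Theorem \ref{ss} applies to Serre quotients and to opposite categories. This allows us to pass
from simple objects to objects with a chain condition.
\begin{propn}
\label{noeth}
If an object $M$ of a $\Cc$-category $\Ac$ is Noetherian (Artinian), then so is $M\tp W$ for every $W\in\Cc$.
\end{propn}
\begin{proof}
Replacing $\Ac$ by the full subcategory of subquotients of the objects $M\tp W$, we may assume that $\Ac$ is
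essentially small. The category $\Cc^{op}$, with reversed arrows, is again of the kind considered in Subsection
\ref{cat}; in case (b) it is equivalent to the category of modules over $H$ with the opposite multiplication.
Since $\Cc^{op}$ acts on $\Ac^{op}$, it suffices to treat the Noetherian case.

Let $V$ be a generator of $\Cc$, and let $\Tc$ consist of the objects $L$ such that $L\tp V$ is Noetherian.
It is a Serre subcategory stable under $\Cc$, and all its objects are Noetherian. Suppose $M\notin\Tc$.
By Noetherian induction we may assume that all proper quotients of $M$ lie in $\Tc$. Then $M$ is simple in
the $\Cc$-category $\Ac/\Tc$, and no nonzero subobject of $M$ lies in $\Tc$. The object $X=M\tp V$ has no nonzero
subobject $L\in\Tc$ either, because (\ref{adj}) would give a nonzero morphism $L\tp{}^*V\to M$.

Consider a chain $L_1\subset L_2\subset\ldots$ in $X$. By Theorem \ref{ss}, $X$ is semisimple of finite
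length in $\Ac/\Tc$. Dropping finitely many terms, we may assume that $L_n/L_1\in\Tc$ for all $n$. Let
$L'\subset X$ represent a complement to $L_1$ in $\Ac/\Tc$. Then $L_n\cap L'$ lies in $\Tc$, so it is zero. Hence the
chain $L_n/L_1$ embeds in the object $X/(L_1+L')$, which belongs to $\Tc$ and is therefore Noetherian.
The chain stabilizes. Thus $M\in\Tc$, a contradiction.
\end{proof}
\end{parag}

\section{Clifford theory for smash products}
\label{sCl}
\begin{parag}
In this section $A$ is an arbitrary $H$-module algebra and $B=A\#H$. For a $B$-module $U$, the map
\begin{equation}
\label{ind}
B\tp_AU\to U\tp H,\qquad b\tp u\mapsto b_{(0)}u\tp b_{(1)},
\end{equation}
is an isomorphism of $B$-modules. Indeed, after identifying $B\tp_AU$ with $H\tp U$ it reads
$h\tp u\mapsto h_{(1)}u\tp h_{(2)}$, and its inverse is $u\tp h\mapsto h_{(2)}\tp\gamma^{-1}(h_{(1)})u$.
\begin{thm}
\label{clifford}
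\begin{enumerate}
\item[(i)] If $H$ is cosemisimple, then every simple $B$-module is a direct sum of at most $\dim H$ simple
$A$-modules.
\item[(ii)] If $H$ is semisimple and $M$ is a simple $A$-module, then the $B$-module $B\tp_AM$ and the
$A^H$-module $M$ are semisimple of length at most $\dim H$.
\item[(iii)] If $H$ is semisimple, then a Noetherian (Artinian) $B$-module is Noetherian (Artinian) over $A$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) A simple $B$-module $U$ is finitely generated over $A$, so it has a simple quotient as an $A$-module.
Let $\pi\colon U\to M$ be any such quotient. We regard $A$ as an $H^*$-comodule algebra and identify
$M\tp H^*$ with $\Hom_\KK(H,M)$. Action (\ref{act}) becomes $(af)(h)=(h_{(1)}\tr a)f(h_{(2)})$. Hence the map
$$\psi\colon U\to M\tp H^*,\qquad \psi(u)(h)=\pi(hu),$$
is $A$-linear. Its kernel is a proper $B$-submodule, so $\psi$ is injective. It remains to apply Corollary
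\ref{bounds} (ii) with $\Cc=\Rep H^*$.

(ii) The $B$-module $P=B\tp_AM$ is nonzero and cyclic, so it has a simple quotient. For any such quotient
$U$, the $A$-linear map $M\to P\to U$ is nonzero and thus injective. Since $B$ is free over $A$, we get an
embedding $P\hookrightarrow B\tp_AU\simeq U\tp H$. By Corollary \ref{bounds} (ii), $P$ is semisimple of length
at most $\dim H$. Further, $eP=e\tp M$ is isomorphic to $M$ as a module over $A^H\simeq eBe$. This implies the
second assertion, because for a simple $B$-module $U$ the $eBe$-module $eU$ is zero or simple.

(iii) Let $U$ be such a module. By Proposition \ref{noeth} and (\ref{ind}), the $B$-module $B\tp_AU$
satisfies the same chain condition. The functor $B\tp_A-$ is exact and faithful, so it takes strict
chains of $A$-submodules in $U$ to strict chains of $B$-submodules in $B\tp_AU$.
\end{proof}
\begin{remark}
For group algebras, (i) is the classical theorem of Clifford, and (iii) follows from the lattice theorem
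of J.~W.~Fisher, \cite{F2}. Both arguments use that the group permutes the $A$-submodules.
\end{remark}
\end{parag}

\begin{parag}[Irreducible actions]
Suppose $A\neq0$ has no $H$-stable left ideals other than $0$ and $A$. Then $A$ is a simple $B$-module, and
its endomorphisms are the right multiplications by elements of the division algebra $A^H$. Bergen, Cohen, and
Fischman proved that the right dimension of $A$ over $A^H$ is at most $\dim H$, provided $A$ has finite
Goldie rank, \cite{BCF}. For semisimple $H$ this proviso can be dropped.
\begin{corollary}
If $H$ is semisimple and $A$ is a simple $B$-module, then $B$ is semisimple Artinian, and the right dimension
of $A$ over $A^H$ is at most $\dim H$.
\end{corollary}
\begin{proof}
Taking $U=A$ in (\ref{ind}) we find $B\simeq A\tp H$ as a $B$-module. It is semisimple by Theorem \ref{ss}.
By Wedderburn's theorem, the dimension in question equals the multiplicity of $A$ in $B$. This multiplicity does not exceed
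$\mu(B)/\mu(A)$, which is $\dim H$ by (\ref{mu}).
\end{proof}
\end{parag}

\section{The Jacobson radical}
\label{sRad}
\begin{parag}
Both comodule algebras of Subsection \ref{comod} are covered by one statement.
\begin{propn}
\label{costable}
Let $H$ be semisimple and let $B$ be a right $H$-comodule algebra. Then the coaction maps $J(B)$ into $J(B)\tp H$.
\end{propn}
\begin{proof}
Let $b\in J(B)$, and write $b_{(0)}\tp b_{(1)}=\sum_ib_i\tp h_i$ with $\{h_i\}$ a basis of $H$. For a simple
$B$-module $M$, the module $M\tp H$ is semisimple by Theorem \ref{ss}. So
$0=b(m\tp1)=\sum_ib_im\tp h_i$ for all $m\in M$. Thus each $b_i$ annihilates every simple module.
\end{proof}
\end{parag}

\begin{parag}
For an ideal $I$ of an $H$-module algebra $A$ put $(I:H)=\{a\in A\mid H\tr a\subset I\}$. This is the
largest $H$-stable ideal contained in $I$.
\begin{thm}[Stability of the radical]
\label{main}
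Let $H$ be a finite dimensional Hopf algebra over a field, and let $A$ be an $H$-module algebra.
\begin{enumerate}
\item[(i)] If $H$ is cosemisimple, then $J(A)$ is $H$-stable.
\item[(ii)] If $H$ is semisimple, then $J(A\#H)=(J(A):H)\#H$ and $J(A^H)=J(A)\cap A^H$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is Proposition \ref{costable} for the $H^*$-comodule algebra $A$.

To prove (ii), put $B=A\#H$, $I=(J(A):H)$, and $K=J(B)\cap A$. By Proposition \ref{costable}, $J(B)$ is a right
Hopf module over $H$, where $H$ acts by right multiplication. Its space of coinvariants is $K$, so
$J(B)=K\#H$ by the fundamental theorem on Hopf modules. The ideal $K$ is $H$-stable because
$h\tr a=h_{(1)}a\gamma(h_{(2)})$ in $B$. For $a\in K$, the inverse of $1-a$ in $B$ is coinvariant and therefore
lies in $A$. Hence $K\subset J(A)$, and so $K\subset I$.

Conversely, let $U$ be a simple $B$-module. Since $I$ is $H$-stable, $IU$ is a $B$-submodule. It is proper by
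Nakayama's lemma, as $U$ is finitely generated over $A$. Thus $IU=0$, which proves $I\subset K$.

Finally, $J(eBe)=J(B)\cap eBe$. So an element $a\in A^H$ lies in $J(A^H)$ if and only if $ae\in I\#H$, that is,
$a\in I$. For an invariant element this is equivalent to $a\in J(A)$.
\end{proof}
\begin{corollary}
Let $H$ be a semisimple Hopf algebra over a field of characteristic zero. Then, for every $H$-module algebra
$A$, the radical $J(A)$ is $H$-stable and $J(A\#H)=J(A)\#H$. In particular, $A\#H$ is semiprimitive if and
only if $A$ is.
\end{corollary}
\begin{proof}
By \cite{LR}, both parts of Theorem \ref{main} apply.
\end{proof}
\end{parag}

\section{Concluding remarks}
The hypotheses on $H$ in Theorem \ref{main} cannot be weakened. The algebra $A=H^*$ with the coregular action
has no $H$-stable ideals other than $0$ and $A$, so its radical is stable only if $H$ is cosemisimple. For $A=\KK$, the formula
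for $J(A\#H)$ says that $H$ is semisimple. The bounds in Theorem \ref{clifford} are also sharp. For (i) and for
the restriction to $A^H$, take a non-cyclic group of order four acting on $M_2(\mathbb{C})\times M_2(\mathbb{C})$
or a cyclic group of order $n$ acting in either of the two ways below. The cyclic group permuting the factors of
$A=\mathbb{C}^n$ gives a simple $A\#H$-module of length $n$ over $A$. The same group acting on
$A=M_n(\mathbb{C})$ through conjugation by a diagonal matrix, whose entries are all the $n$-th roots of unity,
gives a simple $A$-module of length $n$ over $A^H$.

Semisimplicity of $\Cc$ enters through Proposition \ref{chain} and through lifting of invariants in the Appendix.
Our argument does not decide whether simple $A\#H$-modules have finite length over $A$ when $H$ is neither
semisimple nor cosemisimple. Nor does it give an explicit value of $N$ in Theorem \ref{insertion}.

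\section{Appendix: proof of Theorem \ref{insertion}}
\begin{parag}
In case (b) the assertion is not affected by extension of scalars, and over an algebraic closure $\Rep H$ is
a fusion category. So we assume that we are in case (a). The proof combines the category of tails of graded
modules, \cite{AZ}, with a Perron--Frobenius count similar to those used for finite categories in
\cite{KMMZ,CST}. Relative growth of graded modules takes the place of length.

Let $I_n\subset V^{\tp n}$ be the sum of the images of insertions, with $I_0=0$, and put $R_n=V^{\tp n}/I_n$.
The $I_n$ form a two-sided ideal in the tensor algebra of $V$, so $R=(R_n)_{n\geq0}$ is a graded algebra in
$\Cc$ generated in degree one. Every morphism $\one\to R_n$ lifts to $V^{\tp n}$, and for $n\geq 1$ the lift is
an insertion. Hence
\begin{equation}
\label{noinv}
\Hom(\one,R_n)=0,\qquad n\geq1.
\end{equation}
We must show that $R_N=0$ for some $N$. Assume the contrary.
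\end{parag}

\begin{parag}[Critical modules]
\label{crit}
By a module we now mean a sequence $M=(M_n)_{n\geq0}$ of objects of $\Cc$ with a unital associative action
$R_m\tp M_n\to M_{m+n}$. We call $M$ {\em bounded} if $M_n=0$ for all large $n$, and {\em finitely generated} if
$R_1\tp M_n\to M_{n+1}$ is an epimorphism for all $n$ starting from some $n_0$. We call $M$ {\em critical} if it is
finitely generated and unbounded, while its quotient by any nonzero submodule is bounded.
A critical module is nonzero in all large degrees.

Every finitely generated unbounded module $M$ has a critical quotient. Indeed, $M/L$ is bounded if and only if
$L_n=M_n$ for some $n\geq n_0$. Each $M_n$ has finite length, so the submodules $L$ with unbounded quotient
are closed under unions of chains, and Zorn's lemma applies.

Let $\Qc$ be the Serre quotient of the category of modules by the bounded ones. A morphism $M\to M'$ in $\Qc$
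is represented by a module map $M_{\geq n}\to M'$ for some $n$. The formula $(M\tp W)_n=M_n\tp W$ makes $\Qc$ a
$\Cc$-category, and this action preserves finitely generated modules.

A critical module $M$ is simple in $\Qc$, and its endomorphisms in $\Qc$ are scalars. To see the latter, represent an
endomorphism by $\phi\colon M_{\geq n}\to M$ with $M_n\neq0$. Since $\KK$ is algebraically closed, there is
$\lambda\in\KK$ such that $\phi-\lambda$ has a nonzero kernel on $M_n$. The kernel of $\phi-\lambda$ is then a nonzero
submodule of $M$, so $\phi=\lambda$ in all large degrees.
\end{parag}

\begin{parag}[Growth]
Fix a critical quotient $S$ of $R$ and a non-principal ultrafilter $\omega$ on the non-negative integers.
For a module $M$ define elements of $[0,\infty]$ by
$$\rho(M)=\lim_{n\to\omega}\frac{d(M_n)}{d(S_n)},\qquad
\rho_0(M)=\lim_{n\to\omega}\frac{\dim\Hom(\one,M_n)}{d(S_n)}.$$
They depend only on the isomorphism class of $M$ in $\Qc$. Both are additive on exact sequences, since $\Cc$
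is semisimple. Moreover,
$$\rho_0\leq\rho,\qquad\rho(S)=1,\qquad\rho(M\tp W)=d(W)\rho(M).$$

Let $S_j$ run over the critical modules, up to isomorphism in $\Qc$, that receive a nonzero morphism in $\Qc$
from some $S\tp W_a$. The module $S$ is among them. If $\Hom_\Qc(S\tp W_a,S_j)\neq0$, then $S_j$ is a quotient of
$S\tp W_a$ and, by (\ref{adj}), $S$ embeds in $S_j\tp W_a^*$. Therefore
$$d(W_a)^{-1}\leq\rho(S_j)\leq d(W_a).$$
Suppose that for finitely many $j$ we are given $m_j$ linearly independent morphisms $S\tp W_a\to S_j$.
Since the $S_j$ are pairwise non-isomorphic simple objects with scalar endomorphisms, these morphisms
define an epimorphism onto $\bigoplus_jS_j^{\oplus m_j}$. Applying $\rho$ we get $\sum_jm_j\leq d(W_a)^2$.
So there are only finitely many $S_j$, and all the spaces $\Hom_\Qc(S\tp W_a,S_j)$ are finite dimensional.
\end{parag}

\begin{parag}[A maximum principle]
\label{max}
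For $M\in\Qc$ put
$$\tau(M)=\sum_ar_a\dim\Hom_\Qc(S\tp W_a,M)\in[0,\infty].$$
We have $0<\tau(S_j)<\infty$ for all $j$. We need three further properties of $\tau$.
\begin{enumerate}
\item[(1)] $\tau(M)\leq\tau(M')+\tau(M/M')$ for $M'\subset M$. This is left exactness of $\Hom$.
\item[(2)] $\tau(M\tp W)=d(W)\tau(M)$. This follows from (\ref{adj}) and (\ref{reg}).
\item[(3)] $\tau(M)=0$ if no $S_j$ is a subquotient of $M$. Indeed, the image of a nonzero morphism
$S\tp W_a\to M$ is represented by an unbounded quotient module of $S\tp W_a$. By Subsection \ref{crit} it has a
critical quotient, which is isomorphic to one of the $S_j$.
\end{enumerate}

Choose $l$ so that the ratio $\alpha=\tau(S_l)/\rho(S_l)$ is as large as possible; then $0<\alpha<\infty$. Put
$W=\bigoplus_aW_a$ and $Y=S_l\tp W$. Consider finite filtrations of $Y$ in $\Qc$, and count the factors
isomorphic to one of the $S_j$. Their number is at most $\rho(Y)/\min_j\rho(S_j)$, which is finite. Take a filtration for which this
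number is maximal, and let $S_j$ occur in it $c_j$ times. The remaining factors have no subquotient
isomorphic to any $S_j$, for otherwise a refinement would increase the count. Properties (1)--(3) give
$$\alpha\rho(Y)=\tau(Y)\leq\sum_jc_j\tau(S_j)\leq\alpha\sum_jc_j\rho(S_j)\leq\alpha\rho(Y).$$
Thus $\sum_jc_j\rho(S_j)=\rho(Y)$. So $\rho$ vanishes on the remaining factors, and then $\rho_0$
vanishes on them too. We conclude that
\begin{equation}
\label{count}
\rho_0(Y)=\sum_jc_j\rho_0(S_j).
\end{equation}
\end{parag}

\begin{parag}
By the choice of $W$, the dimension of $\Hom(\one,Y_n)$ equals the length of the object $(S_l)_n$. It is
therefore at least $d\bigl((S_l)_n\bigr)/\max_ad(W_a)$, and so $\rho_0(Y)>0$. By (\ref{count}), there is a critical module
$M=S_j$ with $\Hom(\one,M_n)\neq0$ for infinitely many $n$.

Take a nonzero morphism $s\colon\one\to M_m$. The images of the morphisms
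$$R_{n-m}\xrightarrow{\ \id\tp s\ }R_{n-m}\tp M_m\longrightarrow M_n,\qquad n\geq m,$$
form a nonzero submodule of $M$. Since $M$ is critical, they are epimorphisms for all large $n$.
Epimorphisms in $\Cc$ split, so (\ref{noinv}) implies $\Hom(\one,M_n)=0$ for all large $n$.
This contradiction proves Theorem \ref{insertion}.\qed
\end{parag}

\end{document}
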